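# The critical energy conjecture and a Denjoy–Koksma inequality for analytic cocycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the critical energy conjecture of Avila, Jitomirskaya and Marx. For every irrational frequency and almost every phase, an analytic one-frequency Jacobi operator has no eigenvalue at which the Lyapunov exponent vanishes. For Schrödinger operators and non-singular Jacobi operators this holds for every phase. The proof rests on a new a priori bound for analytic cocycles, which needs no positivity of the Lyapunov exponent and no arithmetic condition. For frequencies of bounded type, the bound also gives Hölder continuity of the density of states for every analytic potential. For the critical almost Mathieu operator at these frequencies it gives polynomially bounded transfer matrices, Hölder continuous spectral measures and power-law transport.

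## 1. Introduction

Let $\mathbb T=\mathbb R/\mathbb Z$. Throughout, $\alpha=[a_1,a_2,\dots]\in(0,1)$ is irrational, with convergents $p_k/q_k$ and $q_0=1$. We call the $q_k$ *denominators*. For analytic $A:\mathbb T\to M_2(\mathbb C)$ put $A_0=I$ and
$$A_n(x)=A(x+(n-1)\alpha)\cdots A(x),\qquad L(A)=\lim_{n\to\infty}\frac1n\int_{\mathbb T}\log\|A_n(x)\|\,dx .$$

Let $v:\mathbb T\to\mathbb R$ and $c:\mathbb T\to\mathbb C$ be analytic, with $c\not\equiv0$. On $\ell^2(\mathbb Z)$ consider
$$(H_\theta u)_n=c(\theta+n\alpha)u_{n+1}+\overline{c(\theta+(n-1)\alpha)}\,u_{n-1}+v(\theta+n\alpha)u_n .$$
Its cocycle and Lyapunov exponent are
$$A^E(x)=\begin{pmatrix}E-v(x)&-\overline{c(x-\alpha)}\\ c(x)&0\end{pmatrix},\qquad L(E)=L(A^E)-\int_{\mathbb T}\log|c|\ \ge 0 .$$
The Schrödinger case is $c\equiv1$.

Avila's global theory [1], extended to Jacobi operators in [5, 19], divides the spectrum into three parts. An energy is *supercritical* if $L(E)>0$. It is *subcritical* if $L(E)=0$ and $L(A^E(\cdot+iy))$ is constant for small $|y|$. Otherwise it is *critical*. The first two regimes are governed by localization and by almost reducibility [2], and neither method applies to the third.

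Avila, Jitomirskaya and Marx [5] formulated the **critical energy conjecture**: for every irrational $\alpha$ and almost every $\theta$, the spectrum of $H_\theta$ on the set of critical energies is purely singular continuous.

Absence of absolutely continuous spectrum there is known.

**Fact.** If $c$ has no real zero, the set of critical energies has Lebesgue measure zero ([3], and [5] for the Jacobi case). If $c$ has a real zero, $H_\theta$ has no absolutely continuous spectrum [10].

The problem is therefore to exclude eigenvalues.

### Previous results

For general analytic potentials, critical eigenvalues had been excluded only for special frequencies or phases forming sets of measure zero, for instance by Gordon's argument [14]. The other results concern particular self-dual models and use Aubry duality.

- Avila, Jitomirskaya and Marx [5] proved the conjecture for the extended Harper's model.
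- Han [15] extended this, throughout the self-dual region III, to all $\theta$ with $2\theta\notin\alpha\mathbb Z+\mathbb Z$.
- Jitomirskaya [17] treated all phases for the critical almost Mathieu operator, $c\equiv1$ and $v(x)=2\cos2\pi x$.
- Fillman, Ong and Zhang [11] treated its unitary analogue.

### Results

**Theorem A.** *Let $\alpha$ be irrational and let $v$ and $c\not\equiv0$ be analytic. There is a set $\Theta\subset\mathbb T$ of full measure, depending only on $\alpha$ and the real zeros of $c$, with the following property. If $\theta\in\Theta$ and $L(E)=0$, then no nonzero solution of $H_\theta u=Eu$ tends to $0$ as $n\to+\infty$. If $c$ has no real zero, then $\Theta=\mathbb T$.*

*In particular, for $\theta\in\Theta$ the operator $H_\theta$ has no eigenvalue in $\{L=0\}$, and its spectrum on the set of critical energies is purely singular continuous.*

This proves the conjecture in full. When $c$ has zeros, some phases must in general be excluded [5, Proposition 5.1].

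In the extended Harper's model, $v(x)=2\cos 2\pi x$ and $c(x)=\lambda_1e^{-2\pi i(x+\alpha/2)}+\lambda_2+\lambda_3e^{2\pi i(x+\alpha/2)}$. In the self-dual regime $L$ vanishes on the spectrum [19]. Theorem A therefore removes the remaining phase restriction of [5, 15] whenever $c$ has no real zero. This covers region III with $\lambda_1\ne\lambda_3$ and $\lambda_1+\lambda_3\neq\lambda_2$, and also the case $\lambda_2=1>\lambda_1+\lambda_3\ge0$.

Theorem A follows from a statement about arbitrary cocycles. For a finite nonempty set $Z\subset\mathbb T$, let $\Theta(Z)$ be the set of $\theta\notin Z+\alpha\mathbb Z$ such that
$$\limsup_{k\to\infty}\ q_k\min_{0\le j\le Rq_k}\operatorname{dist}(\theta+j\alpha,Z)>0\quad\text{for every }R\in\mathbb N. \tag{1.1}$$
Put $\Theta(\emptyset)=\mathbb T$.

**Theorem B.** *Let $A:\mathbb T\to M_2(\mathbb C)$ be analytic with $\det A\not\equiv0$. Let $Z$ be the zero set of $\det A$ in $\mathbb T$, and let $\ell=L(A)-\frac12\int\log|\det A|\ge0$. Then $\Theta(Z)$ has full measure. For each $\theta\in\Theta(Z)$ there is $\varepsilon_*>0$ such that*
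$$\limsup_{n\to+\infty}\ e^{\ell n}\frac{\|A_n(\theta)\psi\|}{|\det A_n(\theta)|^{1/2}}\ \ge\ \varepsilon_*\|\psi\|\qquad\text{for all }\psi\in\mathbb C^2 .$$
*If $Z=\emptyset$, then $\varepsilon_*$ can be chosen independent of $\theta$.*

The main tool is an a priori bound, Proposition 3.1. It also gives a matrix version of the Denjoy–Koksma bound for Birkhoff sums. For $0<h\le1$ and $\kappa\ge1$, let $\mathcal A(h,\kappa)$ be the set of $1$-periodic $SL(2,\mathbb C)$-valued functions that are holomorphic near the strip $|\operatorname{Im}z|\le h$ and satisfy $\|A\|\le e^{\kappa h}$ on it.

**Theorem C.** *There is an absolute constant $C_0$ such that, for all irrational $\alpha$, all $A,\tilde A\in\mathcal A(h,\kappa)$, all $k\geq1$ and all $n\ge0$,*
$$\max_{x\in\mathbb T}\log\|A_n(x)\|\le nL(A)+C_0\kappa\Big(a_1+\dots+a_k+\frac n{q_k}\Big), \tag{1.2}$$
$$|L(A)-L(\tilde A)|\le\frac{C_0\kappa}{q_k}+e^{C_0\kappa(a_1+\dots+a_k)}\max_{\mathbb T}\|A-\tilde A\| . \tag{1.3}$$

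Say that $\alpha$ has *bounded density* if $\sup_k(a_1+\dots+a_k)/k<\infty$. This includes all numbers of bounded type, such as the golden mean. Let $\mu_\theta$ be the spectral measure of $H_\theta$ at $\delta_0$.

**Theorem D.** *Let $c\equiv1$, let $v$ be analytic, and let $\alpha$ have bounded density. Put $J=[-2-\|v\|_\infty,\,2+\|v\|_\infty]$. There are $C,\gamma>0$ such that the following hold for every $\theta$.*

*(a) $\|A^E_n(\theta)\|\le Cn^Ce^{nL(E)}$ for $E\in J$ and $n\ge1$. The Lyapunov exponent and the integrated density of states are $\gamma$-Hölder on $J$.*

*(b) If $E\in J$ and $L(E)=0$, then for all $\psi\in\mathbb C^2$, $N\ge1$ and $\eta>0$,*
$$\sum_{0\le n<N}\|A_n^E(\theta)\psi\|^2\ge C^{-1}N^\gamma\|\psi\|^2,\qquad \mu_\theta([E-\eta,E+\eta])\le C\eta^\gamma .$$

*(c) Suppose $L$ vanishes on the spectrum, as it does for the critical almost Mathieu operator [8]. Then the spectrum has Hausdorff dimension at least $\gamma$, and for every $p>0$,*
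$$\liminf_{T\to\infty}\ T^{-p\gamma}\,\frac1T\int_0^T\sum_n|n|^p\,|\langle\delta_n,e^{-itH_\theta}\delta_0\rangle|^2\,dt>0 .$$

Continuity of $L$ is due to Bourgain and Jitomirskaya [8]. Hölder continuity was known, under Diophantine conditions, where $L>0$ [13] and in the almost reducible regime [4]. To my knowledge, (a) and (b) are new at critical energies, even for the almost Mathieu operator at the golden mean.

Positive dimension of the critical almost Mathieu spectrum was proved by Helffer, Liu, Qu and Zhou [16] for a dense set of frequencies, and by Qu and Wang [21] for almost every frequency. Both arguments need large partial quotients. Some arithmetic condition is necessary in Theorem D, because that spectrum has dimension zero when $\limsup q_k^{-1}\log q_{k+1}>0$ [7].

### Method

Fix a denominator $q$ and a rate $\lambda$ exceeding $L(A)$ by a large multiple of $1/q$. Consider the time $n$ and phase $x$ that maximize $e^{-\lambda n}\|A_n(x)\|$. We show that $n<4q$. Otherwise, analyticity spreads nearly maximal growth along a horizontal line in the complex strip. Overlapping orbit segments can then be glued into an orbit that grows faster than the Lyapunov exponent allows. The maximum itself may be enormous, but it cancels from the estimates.

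It follows that every orbit meets nearly maximal growth again after a time comparable to $q$. Conservation of area then prevents any solution from decaying.

Several ingredients have precedents. Moving to a horizontal line that avoids small values is an idea of Sorets and Spencer [22]; see also [6]. The gluing step plays the role of the avalanche principle of Goldstein and Schlag [13]. The passage from power laws for solutions to continuity of spectral measures follows Jitomirskaya–Last [18] and Damanik–Killip–Lenz [9]. Apart from the Fact above, which is used only for the last clause of Theorem A, the proofs of Theorems A–C use only classical analysis.

## 2. Elementary lemmas

Write $\|x\|_{\mathbb T}=\operatorname{dist}(x,\mathbb Z)$. Matrix norms are operator norms.

**Lemma 2.1.** *Let $q$ be a denominator and $x\in\mathbb T$. Every point of $\mathbb T$ lies within $2/q$ of some $x+j\alpha$ with $0\le j<q$. Moreover, for all $n\geq 0$ and an absolute constant $C$,*
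$$\sum_{0\le j<n}\frac1{1+q^2\|x+j\alpha\|_{\mathbb T}^2}\le C\Big(1+\frac nq\Big). \tag{2.1}$$

*Proof.* Let $q=q_k$. For $0\le j<q$ we have $|j\alpha-jp_k/q|<1/q$, and the points $x+jp_k/q$ run once through a grid of mesh $1/q$. This gives the first claim. It also shows that any $q$ consecutive terms of (2.1) sum to at most $8\sum_{i\ge0}(1+i^2)^{-1}$. ∎

The next lemma is standard; see [12].

**Lemma 2.2.** *If $B:\mathbb T\to M_2(\mathbb C)$ is continuous, then $\limsup_n\frac1n\log\max_{\mathbb T}\|B_n\|\le L(B)$.*

*Proof.* Fix $N\ge1$ and $\eta>0$, and put $f=\log(\|B_N\|+\eta)$. By unique ergodicity of the rotation by $N\alpha$,
$$\log\|B_{mN}(x)\|\le\sum_{i<m}f(x+iN\alpha)=m\int f+o(m)$$
uniformly in $x$. So the limsup is at most $\frac1N\int f$. Let $\eta\to0$ and then $N\to\infty$. ∎

**Lemma 2.3.** *For $X,Y,W\in M_2(\mathbb C)$ and a unit vector $\psi\in\mathbb C^2$,*
$$\|YX\|\,\|WY\|\le\|WYX\|\,\|Y\|+|\det Y|\,\|X\|\,\|W\|, \tag{2.2}$$
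$$|\det X|\,\|Y\|\le\|YX\|\,\|X\psi\|+\|X\|\,\|YX\psi\| . \tag{2.3}$$

*Proof.* For row vectors $r,r'$ and column vectors $s,s'$,
$$(rYs)(r'Ys')=(r'Ys)(rYs')+\det\begin{pmatrix}r\\ r'\end{pmatrix}\det Y\,\det(s,s').$$
Choose unit vectors $r,s_0,r_0,s'$ with $|rYXs_0|=\|YX\|$ and $|r_0WYs'|=\|WY\|$. Taking $s=Xs_0$ and $r'=r_0W$ gives (2.2).

Let $\psi'$ be a unit vector orthogonal to $\psi$. For every unit vector $w$, Cramer's rule gives
$$\det(X\psi,X\psi')\,w=\det(X\psi,w)\,X\psi'+\det(w,X\psi')\,X\psi .$$
Apply $Y$, take norms, and maximize over $w$. This gives (2.3). ∎

The last lemma is a form of Cartan's estimate.

**Lemma 2.4.** *Let $f$ be holomorphic near $|\zeta|\le16$, with $|f(0)|=1$ and $|f|\le e^H$ on this disc. There is $y\in[-1,1]$ such that $|f(\xi+iy)|\ge e^{-8H}$ for all $\xi\in[-2,2]$.*

*Proof.* Let $\zeta_1,\dots,\zeta_N$ be the zeros of $f$ in $|\zeta|<8$. By Jensen's formula, $N\le H/\log2$. Put
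$$\beta(\zeta)=\prod_{j}\frac{8(\zeta-\zeta_j)}{64-\bar\zeta_j\zeta}.$$
The function $H-\log|f/\beta|$ is harmonic and nonnegative in $|\zeta|<8$, and is at most $H$ at $0$. Harnack's inequality gives $\log|f/\beta|\ge-2H$ for $|\zeta|\le4$.

On $|\zeta|\le 4$ the $j$-th factor of $\beta$ has modulus at least $|\operatorname{Im}\zeta-\operatorname{Im}\zeta_j|/12$. Since $\frac12\int_{-1}^1\log|y-t|\,dy\ge-1$ for all real $t$, some $y\in[-1,1]$ satisfies $\sum_j\log|y-\operatorname{Im}\zeta_j|\ge-N$. For this $y$ and all $|\xi|\le2$,
$$\log|f(\xi+iy)|\ge-2H-N(1+\log12)\ge-8H. \qquad ∎$$

## 3. The a priori bound

Let $q$ be a denominator, let $K\ge1$, and put $S_q=\{|\operatorname{Im}z|\le16/q\}$. Let $B$ be a $1$-periodic $M_2(\mathbb C)$-valued function, holomorphic near $S_q$. Write
$$M(n)=\max_{x\in\mathbb T}\|B_n(x)\|.$$
We call $B$ **$(q,K)$-admissible** if $L(B)\ge0$ and, for all $n\ge0$ and $z\in S_q$,
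$$\|B_n(z)\|\le e^{K(1+n/q)}M(n),\qquad|\det B_n(z)|\le e^{K(1+n/q)} . \tag{3.1}$$

**Proposition 3.1.** *Let $B$ be $(q,K)$-admissible and put $\lambda=L(B)+100K/q$. Then the maximum*
$$D=\max_{n\ge0}e^{-\lambda n}M(n)$$
*is attained at some $n<4q$.*

*Proof.* The maximum exists by Lemma 2.2, and $D\ge1$. Suppose it is attained at some $n\ge4q$. Put $\nu=Kn/q$, so that $\nu\ge4K\ge4$. By (3.1),
$$\|B_t(z)\|\le e^{2\nu}De^{\lambda t},\qquad|\det B_t(z)|\le e^{2\nu}\qquad(0\le t\le n,\ z\in S_q). \tag{3.2}$$

*Step 1: nearly maximal growth recurs along a complex orbit.* Choose $x_0\in\mathbb R$ and unit vectors $e,e'$ with $|\langle e,B_n(x_0)e'\rangle|=M(n)=De^{\lambda n}$. (Inner products are linear in the second argument.) Apply Lemma 2.4, with $H=2\nu$, to
$$f(\zeta)=\langle e,B_n(x_0+\zeta/q)e'\rangle/M(n).$$
With the resulting $y$, put $z=x_0+iy/q$.

Call an integer $b\ge0$ *good* if $\|b\alpha\|_{\mathbb T}\le2/q$. By Lemma 2.4 and periodicity,
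$$\|B_n(z+b\alpha)\|\ge e^{-16\nu}De^{\lambda n}\qquad\text{for every good }b. \tag{3.3}$$
The integer $0$ is good. By Lemma 2.1, any $q$ consecutive nonnegative integers include a good one.

*Step 2: a second maximization.* Put $\lambda_0=L(B)+2K/q$, so that $(\lambda-\lambda_0)n=98\nu$. Let
$$\phi(t)=e^{-\lambda_0t}\|B_t(z)\|.$$
By (3.1) and Lemma 2.2, $\phi(t)\to0$ as $t\to\infty$. So $\phi$ attains its maximum $\phi_*>0$ at some $t_*\geq 0$.

By (3.3), $\phi(n)\ge De^{82\nu}$. By (3.2), $\phi(t)\le De^{51\nu}$ for $t\le n/2$. Hence $t_*>n/2$. Since $n/4\ge q$, there is a good $b$ such that $l=t_*-b$ lies in $[n/4,n/2]$.

*Step 3: gluing.* Apply (2.2) to
$$X=B_b(z),\qquad Y=B_l(z+b\alpha),\qquad W=B_{n-l}(z+t_*\alpha).$$
Here $YX=B_{t_*}(z)$, $WY=B_n(z+b\alpha)$ and $WYX=B_{b+n}(z)$. We bound $\|WY\|$ from below by (3.3). We bound $\|X\|$ and $\|WYX\|$ using $\phi\le\phi_*$, and $\|Y\|$, $\|W\|$, $|\det Y|$ using (3.2). The result is
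$$\phi_*e^{\lambda_0(b+l)}\cdot e^{-16\nu}De^{\lambda n}\le\phi_*e^{\lambda_0(b+n)}\cdot e^{2\nu}De^{\lambda l}+e^{2\nu}\cdot\phi_*e^{\lambda_0b}\cdot e^{2\nu}De^{\lambda(n-l)} .$$
Divide by the left side. Since $L(B)\ge0$, we have $\lambda+\lambda_0\ge100K/q$. Therefore
$$1\le e^{18\nu-(\lambda-\lambda_0)(n-l)}+e^{20\nu-(\lambda+\lambda_0)l}\le e^{-31\nu}+e^{-5\nu}<1,$$
a contradiction. ∎

**Proof of Theorem C.** Let $M(n)=\max_{\mathbb T}\|A_n\|$. The function $m(y)=\log\max_x\|A_n(x+iy)\|$ is convex on $[-h,h]$ by the three lines theorem. Also $m(0)\ge0$ and $m(\pm h)\le\kappa hn$. Hence $m(y)\le m(0)+\kappa n|y|$. So $A$ is $(q,16\kappa)$-admissible for every denominator $q\ge16/h$.

Put $F(N)=\max_{0\le n\le N}\big(\log M(n)-nL(A)\big)\ge0$. Proposition 3.1 gives
$$\log M(n)-nL(A)\le F(4q)+1600\,\kappa\,n/q\qquad\text{for all }n\ge0. \tag{3.4}$$
This also holds when $q<16/h$, because then $\log M(n)\le\kappa hn\le16\kappa n/q$.

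Apply (3.4) with $q=q_{j-1}$ and $n\le 4q_j$. Since $q_j\le2a_jq_{j-1}$, we get
$$F(4q_j)\le F(4q_{j-1})+12800\,\kappa\,a_j .$$
Also $F(4q_0)\le4\kappa$. Summing over $j\le k$ and using (3.4) with $q=q_k$ proves (1.2), with $C_0=13000$.

For (1.3), put
$$\Gamma=e^{C_0\kappa(a_1+\dots+a_k)},\qquad \Lambda=L(A)+C_0\kappa/q_k,\qquad\eta=\max_{\mathbb T}\|A-\tilde A\|.$$
By (1.2), $\|A_n\|\le\Gamma e^{\Lambda n}$ on $\mathbb T$ for all $n$. Expand $\tilde A_n$ using $\tilde A=A+(\tilde A-A)$. A term with $j$ factors $\tilde A-A$ has norm at most $\Gamma^{j+1}\eta^je^{\Lambda(n-j)}$. Hence $\|\tilde A_n\|\le\Gamma(e^\Lambda+\Gamma\eta)^n$. As $\Lambda\geq 0$, this gives $L(\tilde A)\le\Lambda+\Gamma\eta$. Exchanging $A$ and $\tilde A$ proves (1.3). ∎

## 4. Zeros of the determinant

We now make an arbitrary cocycle admissible by dividing it by a scalar function that depends on the scale. For $SL(2,\mathbb C)$ cocycles, and so for Schrödinger operators, one can simply take $B=A$.

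**Lemma 4.1.** *Let $A,Z,\ell$ be as in Theorem B. There is $K\ge1$ such that for every sufficiently large denominator $q$ there is a periodic scalar function $g$, holomorphic and zero-free near $S_q$, for which $B=A/g$ has the following properties.*

*(i) $B$ is $(q,K)$-admissible and $L(B)=\ell$.*

*(ii) If $x\in\mathbb T$, $0<\eta\le1$, and $\operatorname{dist}(x+j\alpha,Z)\ge\eta/q$ for $0\le j<n$, then*
$$|\det B_n(x)|\ge\exp\big(-K\eta^{-2}(1+n/q)\big).$$

*When $Z=\emptyset$, the distance condition in (ii) is vacuous.*

*Proof.* Constants $C$ in this proof depend only on $A$.

*Normalization.* Let $x_1,\dots,x_m$ be the zeros of $\det A$ in $\mathbb T$, listed with multiplicity; $m=0$ is allowed. Put
$$P(z)=\prod_{r=1}^m\big(1-e^{2\pi i(z-x_r)}\big),\qquad P_n(z)=\prod_{0\le j<n}P(z+j\alpha).$$
Choose $h\in(0,1]$ such that $A$ is holomorphic and $\det A/P$ is zero-free near $|\operatorname{Im}z|\le h$. Then $\det A=P(z)e^{2\pi iwz}e^{2\chi(z)}$ with $w\in\mathbb Z$ and $\chi$ holomorphic and periodic. Replacing $A$ by $e^{-\chi}A$ changes neither $Z$ nor $\ell$. So we may assume
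$$\det A(z)=e^{2\pi iwz}P(z).$$
By Jensen's formula, $\int_{\mathbb T}\log|P(x+iy)|\,dx=0$ for all $y\ge0$. In particular $\ell=L(A)$.

Let $\tau=32/q$, with $q$ so large that $\tau\le h$. Using principal square roots, define
$$g(z)=\prod_{r=1}^m\big(1-e^{2\pi i(z+i\tau-x_r)}\big)^{1/2},\qquad\operatorname{Im}z>-\tau .$$
This function is periodic, holomorphic and zero-free, and $g(z)^2=P(z+i\tau)$. Thus $B=A/g$ satisfies $L(B)=\ell\geq0$ and $\int_{\mathbb T}\log|\det B|=0$. Since $\|X\|^2\ge|\det X|$, the latter identity gives $M(n)\ge1$.

*Comparison of heights.* We use the identity
$$|1-e^{2\pi i(x+it)}|^2=4e^{-2\pi t}(\sin^2\pi x+\sinh^2\pi t). \tag{4.1}$$
For $|t'|\le2\tau$ and $\tau/2\le t\le2\tau$, it gives
$$\left|\frac{1-e^{2\pi i(x+it')}}{1-e^{2\pi i(x+it)}}\right|^2\le e^{8\pi\tau}\Big(1+\frac{\sinh^2 2\pi\tau}{\sin^2\pi x+\sinh^2(\pi\tau/2)}\Big)\le\exp\Big(\frac Cq+\frac C{1+q^2\|x\|_{\mathbb T}^2}\Big).$$
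By (2.1), for such $t,t'$ and all real $x$,
$$|P_n(x+it')|\le e^{C(1+n/q)}|P_n(x+it)| . \tag{4.2}$$

*The determinant bound.* For $|y|\le\tau/2=16/q$, (4.2) gives
$$|\det B_n(x+iy)|=e^{-2\pi wyn}\frac{|P_n(x+iy)|}{|P_n(x+i(y+\tau))|}\le e^{C(1+n/q)} .$$

*The norm bound.* For $|y|\le h$ put
$$U(y)=\log\max_{x}\frac{\|A_n(x+iy)\|}{|P_n(x+i(|y|+\tau))|^{1/2}} .$$
On $[0,h]$ we have $U(y)=\log\max_x\|B_n(x+iy)\|$, so $U$ is convex there. On $[-h,0]$, $U$ is the same quantity for the holomorphic cocycle $A(z)/\overline{g(\bar z)}$, so it is convex there too.

We have $U(0)=\log M(n)\ge0$. Also $U(\pm h)\le Cn$, because $|P(x+it)|\ge(1-e^{-2\pi h})^m$ for $t\ge h$. Convexity on each half gives
$$U(y)\le\log M(n)+Cn|y| .$$
For $0\le y\le\tau/2$ this is the first bound in (3.1). For $-\tau/2\le y<0$, apply (4.2) with $t'=\tau+|y|$ and $t=\tau-|y|$. It gives $\log\|B_n(x+iy)\|\le U(y)+C(1+n/q)$. This proves (i).

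*The lower bound.* For real $x\notin Z$, (4.1) gives
$$|\det B(x)|^{-2}=\frac{|P(x+i\tau)|^2}{|P(x)|^2}\le\prod_r\Big(1+\frac{\sinh^2\pi\tau}{\sin^2\pi(x-x_r)}\Big)\le\exp\sum_r\frac C{q^2\|x-x_r\|_{\mathbb T}^2}.$$
If $s\ge\eta$ and $0<\eta\le1$, then $s^{-2}\le2\eta^{-2}/(1+s^2)$. So (ii) follows from (2.1). ∎

## 5. Solutions do not decay

The next proposition shows that nearly maximal growth recurs on the orbit of every real phase. There are two cases. In the first, the orbit soon becomes much denser than $1/q$. In the second, the rotation is nearly periodic at scale $q$.

Given $K\ge1$, put
$$d=\lceil3K\rceil,\qquad R_1=\lceil e^{5K}\rceil,\qquad R_2=2^{d+3}(d+2)!,\qquad R_3=2R_1R_2 .$$

**Proposition 5.1.** *There is $\varepsilon_1=\varepsilon_1(K)>0$ with the following property. Let $B$ be $(q,K)$-admissible and put $\lambda_1=L(B)+101K/q$. Assume that one of the following holds:*

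*(I) some denominator $q'$ lies in $[R_1q,R_1R_2q]$;*

*(II) $\|q\alpha\|_{\mathbb T}\le1/(R_2q)$.*

*Then for every $\theta\in\mathbb T$ there are $\Delta>0$ and integers $n\ge0$ and $b\in[q,R_3q]$ such that*
$$\|B_t(\theta)\|\le\Delta e^{\lambda_1t}\ \text{ for all }t\ge0,\qquad\|B_n(\theta+b\alpha)\|\ge\varepsilon_1\Delta e^{\lambda_1n}. \tag{5.1}$$

*Proof.* Let $D$ be as in Proposition 3.1, attained at $n_0<4q$. Choose $x_0\in\mathbb T$ with $\|B_{n_0}(x_0)\|=M(n_0)$. Since $\lambda_1=\lambda+K/q$,
$$\|B_{n_0}(x_0)\|\ge e^{-4K}De^{\lambda_1n_0},\qquad\|B_t(z)\|\le e^KDe^{\lambda_1t}\quad(t\ge0,\ z\in S_q). \tag{5.2}$$

*Case (I).* By (3.1), $\|B_{n_0}\|\le e^{5K}M(n_0)$ on $S_q$. By Cauchy's estimate, the derivative of $B_{n_0}$ has norm at most $\frac q{16}e^{5K}M(n_0)$ on $\mathbb R$.

By Lemma 2.1 applied to $q'$, there is $b\in[q,q+q')$ with
$$\|\theta+b\alpha-x_0\|_{\mathbb T}\le2/q'\le2e^{-5K}/q.$$
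Hence $\|B_{n_0}(\theta+b\alpha)\|\ge\frac12M(n_0)$. So (5.1) holds with $\Delta=D$, $n=n_0$ and any $\varepsilon_1\le\frac12e^{-4K}$.

*Case (II).* Let $\delta\equiv q\alpha\pmod1$ with $|\delta|=\|q\alpha\|_{\mathbb T}$, and put $S=2/(q|\delta|)\ge2R_2$. For $0<r\le16/q$ define
$$\Omega(r)=\sup\big\{e^{-\lambda_1t}\|B_t(\theta+j\alpha+z)\|:\ t\ge0,\ 0\le j<q,\ z\in\mathbb C,\ |z|\le r\big\}\ \ge1 .$$
By (5.2) and Lemma 2.1,
$$\Omega(16/q)\le e^KD,\qquad\Omega(2/q)\ge e^{-4K}D.$$

By the three circles theorem, $\log\Omega(r)$ is a supremum of convex functions of $\log r$, and so is convex in $\log r$. Its average slope between $r=2/q$ and $r=16/q$ is at most $5K/\log8\le d$. Its slope is therefore at most $d$ for $r\le2/q$. Setting $\Delta=\Omega(|\delta|)$, we obtain
$$\Omega(2/q)\le S^d\Delta .$$
The first inequality in (5.1) holds by the definition of $\Delta$.

Choose $n\ge0$, $0\le j<q$, unit vectors $e,e'$ and a point $|\zeta_0|\le1$ such that
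$$f(\zeta)=\Delta^{-1}e^{-\lambda_1n}\,\langle e,B_n(\theta+j\alpha+\zeta\delta)e'\rangle$$
satisfies $|f(\zeta_0)|\ge\frac12$. We have $|f|\le S^d$ on $|\zeta|\le S$.

Let $\Pi$ be the polynomial of degree at most $d$ that agrees with $f$ at $1,\dots,d+1$. Put $\omega(\zeta)=\prod_{l=1}^{d+1}(\zeta-l)$. Hermite's remainder formula, together with $S\geq 2(d+1)$, gives
$$|f(\zeta_0)-\Pi(\zeta_0)|=\left|\frac1{2\pi i}\oint_{|\xi|=S}\frac{\omega(\zeta_0)f(\xi)}{\omega(\xi)(\xi-\zeta_0)}\,d\xi\right|\le\frac{(d+2)!\,S^{d+1}}{(S/2)^{d+2}}\le\frac14 .$$
So $|\Pi(\zeta_0)|\ge\frac14$. By Lagrange's formula, there is $l\in\{1,\dots,d+1\}$ such that $|f(l)|$ is at least a positive constant depending only on $d$.

Put $b=j+lq$. Then $q\le b\le R_3q$ and $\theta+j\alpha+l\delta\equiv\theta+b\alpha\pmod1$. This gives the second inequality in (5.1). ∎

**Proof of Theorem B.** We first check that $\Theta(Z)$ has full measure. Fix $R$ and $\eta>0$. Let $E_k$ be the set of $\theta$ such that $\operatorname{dist}(\theta+j\alpha,Z)<\eta/q_k$ for some $0\le j\le Rq_k$. Its measure is at most $2\eta(R+1)\,\#Z$. If (1.1) fails for this $R$, then $\theta\in\liminf_kE_k$. By Fatou's lemma, this set also has measure at most $2\eta(R+1)\,\#Z$. Let $\eta\to0$ and take the union over $R$. The set $Z+\alpha\mathbb Z$ is countable, so $\Theta(Z)$ has full measure.

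Now fix $\theta\in\Theta(Z)$ and a unit vector $\psi$. Take $K$ from Lemma 4.1 and put $R=R_1R_3$. There are $\eta\in(0,1]$ and infinitely many denominators $Q$ with
$$\operatorname{dist}(\theta+j\alpha,Z)\ge\eta/Q\qquad(0\le j\le RQ). \tag{5.3}$$
If $Z=\emptyset$, take $\eta=1$. For each sufficiently large such $Q$, we bound
$$\sigma=\sup_{t\ge Q}\ e^{\ell t}\frac{\|A_t(\theta)\psi\|}{|\det A_t(\theta)|^{1/2}}$$
from below by a positive constant depending only on $K$ and $\eta$. This will prove the theorem.

If some denominator lies in $[R_1Q,R_1R_2Q]$, put $q=Q$; then (I) holds. Otherwise let $q$ be the largest denominator below $R_1Q$. The next denominator then exceeds $R_1R_2Q>R_2q$. Since $\|q_k\alpha\|_{\mathbb T}<1/q_{k+1}$, condition (II) holds. In both cases $Q\le q\le R_1Q$.

Let $B$ be given by Lemma 4.1 for this $q$, and let $\Delta,n,b$ be given by Proposition 5.1. Then $Q\le b\le RQ$ and $\lambda_1=\ell+101K/q$. Since $\eta/Q\ge\eta/q$, (5.3) and Lemma 4.1(ii) give
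$$|\det B_b(\theta)|\ge\varepsilon_2:=\exp\big(-K\eta^{-2}(1+R_3)\big).$$
The quotient defining $\sigma$ does not change when $A$ is replaced by $B$. So (3.1) gives
$$\|B_t(\theta)\psi\|\le\sigma\,e^{K}e^{(K/q-\ell)t}\qquad(t\ge Q). \tag{5.4}$$

Apply (2.3) with $X=B_b(\theta)$ and $Y=B_n(\theta+b\alpha)$, and use (5.1):
$$\varepsilon_2\,\varepsilon_1\Delta e^{\lambda_1n}\le\Delta e^{\lambda_1(b+n)}\|B_b(\theta)\psi\|+\Delta e^{\lambda_1b}\|B_{b+n}(\theta)\psi\| .$$
Divide by $\Delta e^{\lambda_1n}$ and insert (5.4):
$$\varepsilon_1\varepsilon_2\le\sigma e^Ke^{102Kb/q}\big(1+e^{-(2\ell+100K/q)n}\big)\le2\sigma e^{K+102KR_3}.$$
This is the required lower bound on $\sigma$. ∎

**Proof of Theorem A.** The determinant $\det A^E(x)=c(x)\overline{c(x-\alpha)}$ does not depend on $E$. Let $Z$ be its zero set and put $\Theta=\Theta(Z)$. For $A=A^E$, the number $\ell$ of Theorem B equals $L(E)$.

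Let $\theta\in\Theta$. Then $c_j:=c(\theta+j\alpha)\ne0$ for all $j\in\mathbb Z$. Let $u$ be a nonzero solution of $H_\theta u=Eu$, and put $\Psi_n=(u_n,u_{n-1})^T$. Then $\Psi_0\ne0$, and for $n\ge1$,
$$A^E_n(\theta)\Psi_0=c_0\cdots c_{n-1}\Psi_n,\qquad|\det A_n^E(\theta)|=|c_0\cdots c_{n-1}|^2\,\frac{|c_{-1}|}{|c_{n-1}|}.$$
Hence
$$\frac{\|A_n^E(\theta)\Psi_0\|}{|\det A^E_n(\theta)|^{1/2}}\le\Big(\frac{\|c\|_\infty}{|c_{-1}|}\Big)^{1/2}\|\Psi_n\| .$$
If $L(E)=0$, Theorem B gives $\limsup_{n\to+\infty}\|\Psi_n\|>0$. In particular $E$ is not an eigenvalue. The Fact in Section 1 excludes absolutely continuous spectrum on the critical set. ∎

## 6. Frequencies of bounded density

We prove Theorem D. Suppose $a_1+\dots+a_k\le\rho k$ for all $k$. Then
$$2^{(k-1)/2}\le q_k\le\prod_{j\le k}(1+a_j)\le e^{\rho k}. \tag{6.1}$$
The cocycles $A^z$ with complex energy $|z|\le3+\|v\|_\infty$ all belong to one class $\mathcal A(h,\kappa)$. Constants below depend only on $v$ and $\alpha$. We allow $C$ to increase and $\gamma$ to decrease from line to line.

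### Part (a)

Given $n\ge1$, take $k=\lceil2\log_2n\rceil+1$, so that $q_k\ge n$. Then (1.2) gives $\|A_n^E\|\le Cn^Ce^{nL(E)}$.

For small $\eta=\max_{\mathbb T}\|A-\tilde A\|>0$, take $k=\lfloor\log(1/\eta)/(2C_0\kappa\rho)\rfloor$ in (1.3). By (6.1),
$$|L(A)-L(\tilde A)|\le C\eta^\gamma\qquad\text{on }\mathcal A(h,\kappa).$$
In particular $L$ is Hölder in the complex energy.

Let $\mathcal N$ be the density of states measure. The Thouless formula $L(z)=\int\log|z-E'|\,d\mathcal N(E')$ gives, for $E\in J$ and $0<\eta\le1$,
$$\tfrac12(\log2)\,\mathcal N([E-\eta,E+\eta])\le L(E+i\eta)-L(E)\le C\eta^\gamma .$$
This proves (a).

### Part (b): growth of solutions

Fix $E\in J$ with $L(E)=0$, and write $A=A^E$. Define
$$G_N(x)=\sum_{0\le n<N}A_n(x)^*A_n(x),\qquad g_N=\max_{x\in\mathbb T}\det G_N(x).$$
By (a), $1\le g_N\le CN^C$.

Stack $A_0(z),\dots,A_{N-1}(z)$ into a $2N\times2$ matrix, and let $\Phi_N(z)$ be the vector of its $2\times2$ minors. This vector is holomorphic in $z$. By the Cauchy–Binet formula, $\|\Phi_N\|^2=\det G_N$. On $|\operatorname{Im}z|\le h$ we have $\|\Phi_N\|\le e^{CN}$. The three lines theorem therefore gives
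$$\|\Phi_N(x+iy)\|\le e^{CN|y|}g_N^{1/2}.$$
Cauchy's estimate on discs of radius $h/N$ gives $\|\Phi_N'\|\le CNg_N^{1/2}$ on $\mathbb R$. So there is $C_1\ge1$ such that
$$\det G_N\ge g_N/4\quad\text{on some interval of radius }1/(C_1N). \tag{6.2}$$

Since $q_{k+2}\ge2q_k$, we can fix an integer $s\geq 3$ with $q_{k+s-2}\ge2C_1q_k$ for all $k\ge0$. Put $N=q_k$, $q'=q_{k+s-2}$ and $N'=q_{k+s}$. By Lemma 2.1 and (6.2), for every $\theta$ there is $b\in[N,N+q')$ with
$$\det G_N(\theta+b\alpha)\ge g_N/4.$$
We have $b+N\le2N+q'\le 2q'\le N'$. Hence, as quadratic forms,
$$G_{N'}(\theta)-G_N(\theta)\ \ge\ V:=A_b(\theta)^*G_N(\theta+b\alpha)A_b(\theta),\qquad\det V\ge g_N/4 .$$

The two eigenvalues of $G_{N'}(\theta)^{-1/2}VG_{N'}(\theta)^{-1/2}$ lie in $(0,1]$, and their product is at least $r:=g_N/(4g_{N'})$. So both are at least $r$, that is, $V\ge rG_{N'}(\theta)$. It follows that
$$G_{N'}(\theta)\ge(1-r)^{-1}G_N(\theta)\ge e^rG_N(\theta).$$

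Iterate this along $N_j=q_{sj}$, starting from $N_0=1$, $G_1=I$ and $g_1=1$. With $r_j=g_{N_j}/(4g_{N_{j+1}})$ we get
$$G_{N_m}(\theta)\ge\exp\Big(\sum_{j<m}r_j\Big)I .$$
By (6.1), $g_{N_m}\le C^m$ for $m\ge1$. The product of the $r_j$ telescopes, so the arithmetic–geometric mean inequality gives
$$\sum_{j<m}r_j\ge m\Big(\prod_{j<m}r_j\Big)^{1/m}=\frac m4\,g_{N_m}^{-1/m}\ge\frac m{4C}.$$
For general $N\ge1$ take $m=\lfloor(\log N)/(\rho s)\rfloor$, so that $N_m\le N$. We conclude that
$$G_N(\theta)\ge C^{-1}N^\gamma I\qquad\text{for all }\theta\in\mathbb T,\ N\ge1 . \tag{6.3}$$
This is the first inequality in (b).

### Part (b): the spectral measure

It suffices to treat small $\eta$. Let $z=E+i\eta$, $w=(H_\theta-z)^{-1}\delta_0$ and $\psi=(w_1,w_0)^T$. Then
$$(w_{n+1},w_n)^T=A_n^z(\theta+\alpha)\psi\qquad(n\ge0).$$

By (a), $\|A_n^E\|\le\Gamma:=CN^C$ on $\mathbb T$ for all $n\le N$. Choose $N=\lfloor\eta^{-\beta}\rfloor$, with $\beta>0$ a constant so small that $4N\Gamma^3\eta\le1$ for all small $\eta$. Expanding the product as in the proof of (1.3), we get for $n\le N$
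$$\|A_n^z-A_n^E\|\le\Gamma\big((1+\Gamma\eta)^n-1\big)\le2N\Gamma^2\eta\le\frac1{2\Gamma}.$$
Since $\det A_n^E=1$, we have $\|A_n^E\psi\|\ge\|\psi\|/\Gamma$. Thus $\|A_n^z\psi\|\ge\frac12\|A_n^E\psi\|$ for $n\le N$. By (6.3) at the phase $\theta+\alpha$,
$$\|w\|^2\ge C^{-1}N^\gamma|w_0|^2.$$

The resolvent identity gives $\eta\|w\|^2=\operatorname{Im}w_0\le|w_0|$. Hence $\eta|w_0|\le CN^{-\gamma}$, and
$$\mu_\theta([E-\eta,E+\eta])\le2\eta\operatorname{Im}w_0\le C\eta^{\beta\gamma}.$$
Decreasing $\gamma$ completes the proof of (b).

### Part (c)

If $L$ vanishes on the spectrum, then (b) gives $\mu_\theta(I)\le C|I|^\gamma$ for every interval $I$. The dimension bound follows from the mass distribution principle.

The transport bound follows from the Guarneri–Combes theorem (see [20]). It states that if the spectral measure of a vector in $\ell^2(\mathbb Z)$ is uniformly $\gamma$-Hölder, then the time-averaged $p$-th moment of its position is at least a positive constant times $T^{p\gamma}$ for large $T$. ∎
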